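# A Subspace Theorem for logarithms, and the values of Euler's continued fraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Schmidt–Schlickewei Subspace Theorem to a class of linear forms whose coefficients are complex or $p$-adic logarithms of algebraic numbers. For values of Euler's continued fraction for the logarithm and arctangent, and more generally for integrals of rational functions over $\mathbb Q$, we deduce multiplicative linear independence measures with optimal exponent. Each such number, if irrational, has irrationality exponent 2, and its expansion in every integer base has superlinear complexity.

## 1. Introduction

The main theorem of Euler's paper [E] is the identity

$$
E(b,k):=\cfrac{1}{b-\cfrac{k}{3b-\cfrac{4k}{5b-\cfrac{9k}{7b-\cdots}}}}=\int_0^1\frac{b\,dx}{b^2-kx^2}\qquad(b>0,\ k<b^2).
$$

For example, $E(3,1)=\frac12\log 2$ and $E(1,-1)=\pi/4$. Euler uses it to approximate logarithms and arctangents by rational numbers. We study how well these numbers can be approximated, singly and jointly.

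### Previous results

Write $\mu$ for the irrationality exponent. The best results known to me are the following.

* OpenAI [O] proved $\mu(\pi)=2$.
* Liu, Jiang and Zhang [LJZ] and Chudnovsky [C1] proved $\mu(\log a)=2$ for positive rational $a\neq1$. The paper [C1] also treats arctangents of rationals and normalized values such as $(\log\alpha)/\sqrt D$. I therefore regard exponent 2 for a single value $E(b,k)$ at rational parameters as known.
* Chudnovsky [C2] proved $|b_0+\sum_{k=1}^g b_k\log a_k|\gg(\max|b_k|)^{-g-\varepsilon}$ for multiplicatively independent positive rationals $a_k$.
* Chudnovsky [C3] proved $\mu(\log a)\le \rho(a)+2$ for positive algebraic $a\ne1$. Here $\rho(a)$ is the rank of the group generated by the ratios of the conjugates of $a$.
* Yu [Y1] proved $|\pi-p/q|\gg q^{-1-\varepsilon}$ when $q$ is composed of primes from a fixed finite set. His paper [Y2] treats Ridout's theorem for $\pi$.

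We prove one theorem that contains the inequalities just listed and the classical Subspace Theorem [BG, Chapter 7].

### The main theorem

A *formal logarithm* is an element of $\overline{\mathbb Q}\otimes_{\mathbb Z}\overline{\mathbb Q}^{\times}$. Galois automorphisms act on both factors.

Let $\iota$ embed $\overline{\mathbb Q}$ in $\mathbb C$ or in $\mathbb C_p$. A *value* of a formal logarithm $\eta$ at $\iota$ is any number $\sum_j\iota(\beta_j)\ell_j$, where $\eta=\sum_j\beta_j\otimes\alpha_j$ and

* $\exp\ell_j=\iota(\alpha_j)$ in the complex case;
* $|\iota(\alpha_j)|_p=1$ and $\ell_j=\log_p\iota(\alpha_j)$ in the $p$-adic case.

The complex values of $0$ are exactly the elements of $2\pi i\overline{\mathbb Q}$. This holds because the $\mathbb Q$-space of logarithms of algebraic numbers, modulo $2\pi i\mathbb Q$, is $\mathbb Q\otimes\overline{\mathbb Q}^{\times}$.

Let $K$ be a number field. Its absolute values $|\cdot|_v$ are normalized to extend the usual ones on $\mathbb Q$. Put
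$$n_v=\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]},\qquad \|x\|_v=\max_j|x_j|_v,\qquad H(x)=\prod_v\|x\|_v^{n_v}.$$

Fix $r,g\ge0$ with $n=r+g\geq1$. Fix an $r\times g$ matrix $\eta$ of formal logarithms whose entries are invariant under $\mathrm{Gal}(\overline{\mathbb Q}/K)$. Write $x=(y,z)$, with $r$ variables $y$ and $g$ variables $z$. A linear form is *admissible* at $\iota$ if it has one of the following types.

* **(I)** $\iota(B)\cdot z$, where $0\neq B\in\overline{\mathbb Q}^g$.
* **(II)** $\iota(A)\cdot y-\lambda\cdot z$, where $0\ne A\in\overline{\mathbb Q}^r$ and each $\lambda_k$ is a value of $(A\eta)_k$ at $\iota$.

A hyperplane is *special* if it is given by $c\cdot z=0$ with $0\ne c\in K^g$, or by $u\cdot y=0$ with $0\neq u\in K^r$ and $u\eta=0$.

**Theorem 1.** *Let $S$ be a finite set of places of $K$. For each $v\in S$, fix an embedding $\iota_v$ inducing $v$ and linearly independent forms $L_{v,1},\dots,L_{v,k_v}$ admissible at $\iota_v$. Let $\varepsilon>0$. Then, with finitely many exceptions, the points $x\in\mathbb P^{n-1}(K)$ satisfying*

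$$
\prod_{v\in S}\prod_{j=1}^{k_v}\left(\frac{|L_{v,j}(\iota_vx)|_v}{\|x\|_v}\right)^{n_v}\le H(x)^{-n-\varepsilon}\tag{1}
$$

*lie in finitely many special hyperplanes.*

For $r=0$ this is the Schmidt–Schlickewei theorem, which the proof does not use. The exponent $n$ cannot be lowered in general, by Minkowski's theorem.

### Consequences

Regard $\overline{\mathbb Q}$ as a subfield of $\mathbb C$. Let $\mathcal P$ be the $\mathbb Q$-vector space of real numbers $\vartheta+\lambda$, where $\vartheta\in\mathbb Q$ and $\lambda$ is a value of a formal logarithm invariant under $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$.

This space contains $\beta\pi$ for every real algebraic $\beta$. It also contains $\int_0^1R(x)\,dx$ for every $R\in\mathbb Q(x)$ without poles on $[0,1]$. Indeed, by partial fractions, the integral is a rational number plus a value of
$$\sum_\alpha \operatorname{Res}_\alpha R\otimes(1-1/\alpha),$$
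summed over the poles $\alpha$ of $R$. In particular, $\mathcal P$ contains all rational linear combinations of Euler's values $E(b,k)$ with $b,k\in\mathbb Q$.

Fix a finite, possibly empty, set $S_0$ of primes. For an integer $b\ne0$, let $b^*$ be the largest divisor of $|b|$ with no prime factor in $S_0$. Put $0^*=1$. Let $\langle\xi\rangle$ denote the distance from $\xi$ to $\mathbb Z$.

**Corollary 2.** *Let $\xi_1,\dots,\xi_g\in\mathcal P$, with $1,\xi_1,\dots,\xi_g$ linearly independent over $\mathbb Q$. For every $\varepsilon>0$ there is $c>0$ such that:*

*(a) every nonzero $(b_0,\dots,b_g)\in\mathbb Z^{g+1}$, with $B=\max|b_k|$, satisfies*
$$|b_0+b_1\xi_1+\dots+b_g\xi_g|\ge\frac{c}{b_1^*\cdots b_g^*\,B^{\varepsilon}};$$

*(b) every integer $q\ge1$ satisfies $\;q^*\langle q\xi_1\rangle\cdots\langle q\xi_g\rangle\ge c\,q^{-\varepsilon}$.*

Even for logarithms of rationals, (a) strengthens [C2], since it replaces $B^g$ by $b_1^*\cdots b_g^*$. The case $g=1$ gives $\mu(\xi)=2$ for every irrational $\xi\in\mathcal P$. Examples, irrational by Baker's theorem, are
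$$\pi+\log2,\qquad \sqrt[3]2\,\pi,\qquad \int_0^1\frac{dx}{1+x^3}.$$

**Corollary 3.** *Let $\xi\in\mathcal P$ be irrational. Let $p(k)$ count the distinct blocks of length $k$ in its expansion to an integer base $b\ge2$. Then $p(k)/k\to\infty$.*

Automatic sequences have $p(k)=O(k)$ [Co]. So no finite automaton generates the digits of $\log 2$, or of any $E(b,k)$ with rational $b$ and rational $k\ne0$. Adamczewski and Bugeaud [AB] proved the analogue of Corollary 3 for algebraic numbers.

**Corollary 4.** *Let a real irrational $\xi$ be a value of an arbitrary formal logarithm $\eta_0$. Let $R$ be the dimension of the $\overline{\mathbb Q}$-span of the Galois conjugates of $(1,\eta_0)$. Then $\mu(\xi)\le R+1$. In particular, $\mu(E(b,k))\le[\mathbb Q(b,k):\mathbb Q]+1$ for real algebraic parameters with $k\neq0$.*

The case $\eta_0=1\otimes a$ is the theorem of [C3].

**Scope.** The results are ineffective. They do not give the homogeneous Lang–Waldschmidt conjecture, which predicts a further factor $B$ in (a) for logarithms when $b_0=0$ and $S_0=\emptyset$. I have not consulted the full text of [Y2], so I claim no priority for Corollaries 2 and 3 for the single number $\pi$.

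### Method and credit

The framework comes from [O]: interpolation with separated weights, its proof through a curve inequality, and truncation of the logarithm. It builds on Roth's method, Laurent's determinants [La] and Philippon's multiplicity estimates [P]. Interpolation with several torus coordinates appears, under different hypotheses, in [C1, C2]. Boxes of centres adapted to all embeddings appear in [C3], and counting row labels to obtain divisibility appears in [Y1].

The main new step is to treat the determinant as a polynomial in the hypothetical solutions. Up to a negligible error, this one polynomial vanishes along each of the given admissible hyperplanes to about $1/n$ of its weighted degree. Using a torus with multiplication by a ring of integers makes this possible at every place.

We write $|s|$ for the sum of the entries of a multi-index, and $\mathbb N=\{0,1,\dots\}$.

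## 2. Interpolation

Fix integers $m,V,N,\kappa\ge1$ and $f\ge0$, and a rational $\theta\in(0,1)$. Put $e=m+f$ and $Q=e!\,(4e^2V/\theta)^e$. Assume

$$N>4fe^2,\qquad \kappa N^f\theta^m\le\tfrac12.\tag{2}$$

Let $G=(\mathbb C^\times)^f\times\mathbb C^m$, with coordinates $(Y,X)$. Suppose we are given:

1. integers $w_1,\dots,w_m$ with $w_i>Qw_1\cdots w_{i-1}$ for every $i\ge 1$;
2. vectors $b_1,\dots,b_m\in\mathbb C^f$ such that $c\cdot b_i\neq0$ for all $i$ and all nonzero $c\in\mathbb Z^f$ with $\max|c_l|\le Q$;
3. $\kappa$ points $(\gamma,p)\in G$, called *centres*, such that for each $i$ the $\kappa$ pairs $(\gamma,p_i)$ are distinct.

Give $Y^hX^a$ the *degree* $NV|h|+w\cdot a$. At a centre, use the local coordinates $(t,U)$ defined by
$$Y_l=\gamma_l(1+t_l),\qquad X_i=p_i+\sum_l b_{il}\log(1+t_l)+U_i.$$
Give $t^sU^\beta$ the *weight* $V|s|+w\cdot\beta/\theta$.

**Proposition 5.** *For arbitrarily large integers $D$, the coefficients of all local monomials of weight less than $D$, at all centres simultaneously, can be prescribed arbitrarily by a polynomial in $\mathbb C[Y,X]$ of degree at most $D$.*

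**Proof.** Put $\sigma=1/(4e)$. For an irreducible curve $C\subset G$, define
$$
\deg C=\sum_{\mathfrak p}\max_{l,i}\Big\{0,-\frac{\operatorname{ord}_{\mathfrak p}Y_l}{NV},-\frac{\operatorname{ord}_{\mathfrak p}X_i}{w_i}\Big\},\qquad
\operatorname{mult}C={\sum_{\mathfrak p}}'\min_{l,i}\Big\{\frac{\operatorname{ord}_{\mathfrak p}t_l}{V},\frac{\theta\operatorname{ord}_{\mathfrak p}U_i}{w_i}\Big\}.
$$
The first sum runs over the smooth projective model of $C$, and the second over its points above centres. We first prove

$$\deg C\ge(1+\sigma)\operatorname{mult}C.\tag{3}$$

Suppose that $C$ violates (3).

*Step 1: a subvariety of high multiplicity.* Call the commuting vector fields
$$\nabla_l=Y_l\frac{\partial}{\partial Y_l}+\sum_ib_{il}\partial_i,\qquad \partial_i=\frac{\partial}{\partial X_i}$$
the *frame*, and give them weights $V$ and $w_i/\theta$. Locally they are $(1+t_l)\partial/\partial t_l$ and $\partial/\partial U_i$. They do not increase degrees, and they lower weighted vanishing orders by at most their weights.

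By (2), $\kappa N^f\theta^m(1+2\sigma)^e<1$. Counting lattice points in simplices therefore gives, for large $D$, a nonzero polynomial $P$ of degree at most $D$ and weighted order at least $(1+2\sigma)D$ at every centre.

Every frame derivative of $P$ of weight at most $\sigma D$ vanishes on $C$. Otherwise it would have at least $(1+\sigma)D\operatorname{mult}C$ zeros and at most $D\deg C$ poles on the model of $C$.

For $0\le j\le e$, let $\mathfrak a_j$ be the ideal generated by the frame derivatives of $P$ of weight at most $jD/(4e^2)$. Choose irreducible components $Z_j$ of their zero sets in $G$ with
$$C\subset Z_e\subset\dots\subset Z_0\neq G.$$
Two consecutive ones coincide, say $Z=Z_j=Z_{j+1}$. Let $k\geq1$ be the codimension of $Z$, and $(R,\mathfrak m)$ the local ring of $G$ at its generic point.

*Step 2: Bézout's inequality.* Call $k$ vector fields *normal* if they induce a basis of the normal space $(\mathfrak m/\mathfrak m^2)^\vee$. Let $\mathcal A$ be a normal subset of the frame. Let $\mathcal B$ be a set of coordinates whose partial derivatives are normal. Equivalently, the coordinates outside $\mathcal B$ form a transcendence basis of $\mathbb C(Z)$. Let $\rho_{\mathcal B}$ be the degree of $\mathbb C(Z)$ over the field they generate. We claim

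$$\rho_{\mathcal B}\prod_{\mathcal B}(\text{degrees})\le k!\,(4e^2)^k\prod_{\mathcal A}(\text{weights}).\tag{4}$$

Let $\ell$ be the length of $R/\mathfrak a_jR$. Write $\partial^\alpha$ for monomials in the members of $\mathcal A$, and choose $\varphi_1,\dots,\varphi_k\in\mathfrak m$ dual to $\mathcal A$ modulo $\mathfrak m$. List the multi-indices of weight at most $D/(4e^2)$ as $\alpha_1,\alpha_2,\dots$, with $|\alpha_i|$ nondecreasing.

By Leibniz's rule, the sets
$$\mathfrak b_i=\{\varphi\in R:\partial^{\alpha_1}\varphi,\dots,\partial^{\alpha_i}\varphi\in\mathfrak m\},\qquad \mathfrak b_0=R,$$
are ideals. They contain $\mathfrak a_j$, because $\mathfrak a_{j+1}$ vanishes on $Z$. Also $\varphi^{\alpha_i}\in\mathfrak b_{i-1}\setminus\mathfrak b_i$. Thus $\ell$ is at least the number of listed multi-indices, and hence at least the volume of their simplex:
$$\ell\ge\frac{(D/(4e^2))^k}{k!\prod_{\mathcal A}(\text{weights})}.$$

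For an upper bound, work over an algebraic closure of the field generated by the coordinates outside $\mathcal B$. There $Z$ gives $\rho_{\mathcal B}$ isolated zeros of $\mathfrak a_j$ in affine $k$-space, each of length $\ell$. Translate so that these points have no zero coordinate. Then replace each coordinate by a new variable raised to the degree of that coordinate.

The generators now have ordinary degree at most $D$, and we obtain $\rho_{\mathcal B}\prod_{\mathcal B}(\text{degrees})$ isolated zeros of length $\ell$. Bézout's inequality for $k$ generic linear combinations of the generators gives $\ell\rho_{\mathcal B}\prod_{\mathcal B}(\text{degrees})\le D^k$. This proves (4).

*Step 3: the shape of $Z$.* Let $I(\mathcal A)=\{i:\partial_i\in\mathcal A\}$ and $I(\mathcal B)=\{i:X_i\in\mathcal B\}$. Put $w(I)=\prod_{i\in I}w_i$. By (4),
$$\rho_{\mathcal B}\,w(I(\mathcal B))\le Q\,w(I(\mathcal A)).$$
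By hypothesis 1, the products $w(I)$ of distinct sets differ by a factor greater than $Q$.

Among the sets $I$ for which $(\partial_i)_{i\in I}$ is independent in the normal space, choose the one maximizing $w(I)$. It equals $I(\mathcal B)$ for some $\mathcal B$, which we fix. The last inequality now forces

$$I(\mathcal A)=I\ \text{ for every normal }\mathcal A,\qquad \rho_{\mathcal B'}\le Q\ \text{ whenever }I(\mathcal B')=I.\tag{5}$$

If $I$ were empty, then $k\le f$, and (4) would give $N\le4fe^2$. This contradicts (2), so we may fix $i\in I$.

By (5), every $\partial_{i'}$ with $i'\notin I$ is tangent to $Z$, since it belongs to no normal subset of the frame. Also, the frame fields other than $\partial_i$ do not span the normal space. A nonzero conormal vector therefore annihilates all of them. This means that

$$dX_i=\sum_lb_{il}\,\frac{dY_l}{Y_l}\quad\text{on }Z.\tag{6}$$

Suppose some $Y_{l_0}$ lies outside $\mathcal B$. Regard $\mathbb C(Z)$ as a function field in one variable over the field $k_1$ generated by the other coordinates outside $\mathcal B$. Choose a zero $\mathfrak p$ of $Y_{l_0}$ and put $c_l=\operatorname{ord}_{\mathfrak p}Y_l$, so that $c\ne0$.

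If $Y_l$ is algebraic over $k_1$, then $c_l=0$. Otherwise, replacing $Y_{l_0}$ by $Y_l$ gives another transcendence basis, and (5) yields $|c_l|\le[\mathbb C(Z):k_1(Y_l)]\le Q$. Taking residues of (6) at $\mathfrak p$, relative to $k_1$, gives $c\cdot b_i=0$. This contradicts hypothesis 2.

Hence every $Y_l$ lies in $\mathcal B$, and $\dim Z=m-|I|$. The tangent space of $Z$ is then spanned by the $\partial_{i'}$ with $i'\notin I$. So $Y$ and $X_i$ are constant on $Z$, and by hypothesis 3 the curve $C$ passes through only one centre.

Choose $X_{i'}$ nonconstant on $C$. There $U_{i'}=X_{i'}-p_{i'}$, and comparing its zeros and poles gives $\operatorname{mult}C\le\theta\deg C$. Since $\theta^m\le\frac12$, we have $\theta(1+\sigma)<1$. So $C$ satisfies (3), a contradiction.

*Step 4: from curves to interpolation.* Choose a positive integer $D_0$ such that $D_0/(NV)$ and all $D_0/w_i$ and $D_0\theta/w_i$ are integers. Embed $\mathbb C^e$ in projective space by all monomials of degree at most $D_0$. Let $\mathcal X$ be the closure and $\mathcal L$ its hyperplane class.

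Let $\mathcal I$ be the ideal sheaf that is trivial away from the centres and is generated, in their completed local rings, by the $t_l^{D_0/V}$ and $U_i^{D_0\theta/w_i}$. Blow up $\mathcal I$, with exceptional divisor $\mathcal E$. For the strict transform of the closure of a curve $C\subset G$,
$$\mathcal L\cdot C=D_0\deg C,\qquad \mathcal E\cdot C=D_0\operatorname{mult}C.$$
Every other curve is contracted or disjoint from $\mathcal E$. Since $-\mathcal E$ is relatively ample, (3) shows that $\mathcal L-(1+\sigma)\mathcal E$ is nef.

The class $a\mathcal L-\mathcal E$ is ample for large $a>1$, and $\mathcal L-\mathcal E$ is a positive combination of these two classes. Hence $\mathcal L-\mathcal E$ is ample [Lz, Corollary 1.4.10].

For large $j$, the direct image of $\mathcal O(-j\mathcal E)$ is $\mathcal I^j$ and its higher direct images vanish [Lz, Lemma 5.4.24]. Serre vanishing then gives $H^1(\mathcal X,\mathcal I^j(j\mathcal L))=0$. So the sections of $j\mathcal L$ surject onto the jets modulo $\mathcal I^j$.

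For large $j$, these sections are polynomials of degree at most $jD_0$. All elements of $\mathcal I^j$ have weighted order at least $jD_0$. Take $D=jD_0$. ∎

## 3. Proof of Theorem 1

### 3.1 Reductions

Fix representations of the entries of $\eta$ and of all the values occurring in the forms. Let $F/K$ be a finite Galois extension containing every algebraic number in these data.

Each place of $F$ above $v\in S$ is induced by $\iota_v\circ\phi$ for some $\phi\in\mathrm{Gal}(\overline{\mathbb Q}/K)$. The forms $L_{v,j}$ remain admissible at that embedding: apply $\phi^{-1}$ to their data and use the invariance of $\eta$. With these forms, both sides of (1) are unchanged for $K$-points.

The $K$-points of a special hyperplane over $F$ lie in a special hyperplane over $K$. To see this, take a nonzero trace of a scalar multiple of $c$ or $u$. We may therefore work over $F$, and we suppress the embeddings from the notation.

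Suppose the theorem is false. There are countably many special hyperplanes, so there is a sequence of distinct solutions with only finitely many terms in each of them. The heights tend to infinity, by Northcott's theorem.

Pass to a subsequence on which each ratio $-\log(|L_{v,j}(x)|_v/\|x\|_v)/\log H(x)$ converges in $[0,\infty]$. Replace the positive limits by suitable smaller finite numbers. We obtain constants $c_{v,j}\ge0$ such that, along the sequence,

$$|L_{v,j}(x)|_v\ll\|x\|_vH(x)^{-c_{v,j}},\qquad c_*:=\sum_{v,j}n_vc_{v,j}>n.\tag{7}$$

Let $\mathcal O$ be the ring of integers of $F$. Put $d=[F:\mathbb Q]$ and $f=dg$, and fix a $\mathbb Z$-basis $\mathbf e_1,\dots,\mathbf e_f$ of $\mathcal O^g$. This identifies $\mathcal O^g\otimes F^\times$ with $(F^\times)^f$. Put
$$\omega_z(\zeta)=\sum_{l=1}^f(\mathbf e_l\cdot z)\,\zeta_l.$$

The space $\mathbb Q\otimes\mathcal O^g\otimes F^\times=(F\otimes F^\times)^g$ embeds in the space of $g$-tuples of formal logarithms. After clearing denominators on a basis, we obtain a lattice $\Gamma=q_0\mathcal O^r$, with $q_0$ a positive integer, and a homomorphism
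$$\Gamma\to(F^\times)^f,\qquad u\mapsto\gamma_u,$$
that lifts $u\mapsto u\eta$. In particular, $\gamma_u=1$ implies $u\eta=0$.

**From now on, implied constants and constants $C,C',C_1$ depend only on the data fixed so far.** We choose first a large $m$, then $m$ solutions, and finally a large $D$.

### 3.2 The determinant

Put
$$V=m,\qquad N=\lfloor\exp\sqrt m\rfloor,\qquad \kappa=N^{dr},\qquad \delta=\frac{d\log N}{m}\sim\frac d{\sqrt m}.$$
Choose a rational $\theta>0$ with $\frac14\le N^{dn}\theta^m\le\frac12$. Then (2) holds for large $m$, and

$$1-\theta\le n\delta+O(1/m).\tag{8}$$

Let $\mathcal U\subset\Gamma$ consist of the $\kappa$ elements whose coordinates in a fixed $\mathbb Z$-basis lie in $[0,N)$.

Choose terms $\bar x_i=(\bar y_i,\bar z_i)\in F^n$ of the sequence, for $1\le i\le m$, successively and far enough out. Put $w_i=\lceil\log H(\bar x_i)\rceil$. We can arrange hypothesis 1 and $w_1\ge m^2$.

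Embed $F$ in $\mathbb C$, put $b_i=(\mathbf e_l\cdot\bar z_i)_l$, and take the centres
$$(\gamma_u;\ u\cdot\bar y_1,\dots,u\cdot\bar y_m),\qquad u\in\mathcal U.$$
Hypotheses 2 and 3 hold as soon as the $\bar x_i$ avoid a finite set of special hyperplanes, which depends on $m$ but not on the $\bar x_i$. We arrange this too.

Now let $x_i=(y_i,z_i)$ be $m$ blocks of *indeterminates*. Put

$$\Phi_{u;h,a}=\gamma_u^h(1+t)^h\prod_{i=1}^m\big(u\cdot y_i+\omega_{z_i}(\log(1+t))+U_i\big)^{a_i}.\tag{9}$$

Form the matrix of coefficients $[t^sU^\beta]\Phi_{u;h,a}$, indexed as follows.

* The rows are the $(u,s,\beta)\in\mathcal U\times\mathbb N^f\times\mathbb N^m$ with $m|s|+w\cdot\beta/\theta<D$.
* The columns are the $(h,a)\in\mathbb N^f\times\mathbb N^m$ with $Nm|h|+w\cdot a\le D$.

By Proposition 5, for arbitrarily large $D$ there is a minor $\Delta\in F[x_1,\dots,x_m]$, using all rows, such that $\Delta(\bar x_1,\dots,\bar x_m)\neq0$.

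Let $M$ be the number of rows and put $T=DM$. As $D\to\infty$, the volume and centroid of a simplex give

$$M\sim\frac{N^{dr}\theta^mD^{m+f}}{(m+f)!\,m^f\prod w_i},\qquad \sum_{\text{rows}}w\cdot\beta\sim\frac{\theta m}{m+f+1}\,T.\tag{10}$$

In particular, $\log M!=o(T)$. All rows and columns satisfy

$$|s|\le D/m,\qquad |h|\le D/(Nm),\qquad |a|\le D/m^2.\tag{11}$$

For a polynomial, let $\|\cdot\|_v$ be the sum of the absolute values of its coefficients if $v$ is archimedean, and their maximum otherwise.

**Lemma 6.** *The polynomial $\Delta$ is homogeneous of some degree $D_i$ in each block $x_i$, and*
$$\sum_iw_iD_i\le(n\delta+O(1/m))T,\qquad \sum_vn_v\log^+\|\Delta\|_v=O(T/m).$$

**Proof.** A nonzero entry has degree $a_i-\beta_i$ in $x_i$. Hence $D_i=\sum_{\text{columns}}a_i-\sum_{\text{rows}}\beta_i$. The first bound follows from $w\cdot a\le D$, (8) and (10).

We have $|\gamma_u^h|_v\le\exp(g_vN|h|)\le\exp(g_vD/m)$, with fixed $g_v\ge0$ that vanish for almost all $v$. At an archimedean place, apply Cauchy's estimate on $|t_l|=\frac12$, $|U_i|=1$. It bounds the norm of an entry by
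$$2^{|s|+|h|}\,|\gamma_u^h|_v\,(CN)^{|a|}=\exp O(D/m).$$
So $\log^+\|\Delta\|_v=O(T/m)$ at these places.

For the finite places, truncate the logarithms in the $i$-th factor of (9) after degree $k_i=\lfloor w_i/(\theta m)\rfloor$. This amounts to adding to $U_i$ terms of weight greater than $w_i/\theta$. That substitution acts unitriangularly on the jets of weight less than $D$. Since $\Delta$ uses all rows, it is unchanged.

Now multiply column $(h,a)$ by $\prod_i\operatorname{lcm}(1,\dots,k_i)^{a_i}$. By Chebyshev's bound, this integer is $\exp O(D/m)$. Each entry becomes $\gamma_u^h$ times a polynomial over $\mathcal O$. Summing over the finite places gives the second bound. ∎

### 3.3 Counting labels

We will factor the matrix of $\Delta$ through a set of *labels* $(\chi,\beta')$, with $\beta'\in\mathbb N^m$. The next lemma says that if few values of $\chi$ are available, the $\beta'$ must be large.

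**Lemma 7.** *For every $C$ there is $C'$ such that the following holds for large $m$ and $D$. Let $\Lambda$ be a set with at most $m^CN^{dr-d}D^f$ elements. Take $M$ distinct labels, all but at most $M/m$ of which have $\chi\in\Lambda$. Then*
$$\sum_{\text{labels}}w\cdot\beta'-\sum_{\text{rows}}w\cdot\beta\ \ge\ \tau:=\Big(\delta-\frac{C'\log m}{m}\Big)T.$$

**Proof.** Put $C_1=C+2f+2$ and $\theta'=\theta\exp(\delta-C_1(\log m)/m)$. The number of $\beta'$ with $w\cdot\beta'\le\theta'D$ is asymptotic to $(\theta'D)^m/(m!\prod w_i)$. By (10), the number of labels with such a $\beta'$ and with $\chi\in\Lambda$ is at most
$$(1+o(1))\,m^{C-C_1}m^f(m+f)^fM\le M/m.$$
Thus at least $(1-2/m)M$ of our labels have $w\cdot\beta'>\theta'D$.

By (8), $(1-\theta)\delta=O(1/m)$, so $\theta'\ge\theta+\delta-O((\log m)/m)$. Finally, $\sum_{\text{rows}}w\cdot\beta\le\theta T$. Subtracting proves the lemma. ∎

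### 3.4 Vanishing along admissible hyperplanes

For a linear form $L$, let $\mathfrak J_L$ be the ideal generated by the products $\prod_iL(x_i)^{\mu_i}$ with $w\cdot\mu\ge\tau$. Here $C'$ is fixed large enough for the finitely many applications of Lemma 7 below.

**Lemma 8.** *Let $L=L_{v,j}$. Then $\Delta=\Delta'+\Delta''$, where both summands have the multidegree of $\Delta$, and*
$$\Delta'\in\mathfrak J_L,\qquad \|\Delta''\|_v\le\exp(-T).$$

**Proof.** In both cases we factor the matrix of $\Delta$ as $\mathsf R\mathsf C$. The entry of $\mathsf R$ in row $(u,s,\beta)$ and label $(\chi,\beta')$ will be a scalar times $\prod_iL(x_i)^{\beta_i'-\beta_i}$, and zero unless $\beta'\ge\beta$. Each term of the Cauchy–Binet expansion is then divisible by

$$\prod_iL(x_i)^{\sum_{\text{labels}}\beta'_i-\sum_{\text{rows}}\beta_i}.\tag{12}$$

*Type (I): $L=B\cdot z$.* The lattice $\mathcal O^g\cap FB$ is primitive of rank $d$ in $\mathcal O^g$. Extend a basis of it to a basis of $\mathcal O^g$. In these coordinates write $\log(1+t)=(\zeta',\zeta'')$, and dually $h=(h',h'')$, where $\zeta'$ and $h'$ have $d$ entries. Then
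$$\omega_z(\log(1+t))=\psi(\zeta')L(x)+\omega''_z(\zeta''),$$
with $\psi$ and $\omega_z''$ linear. Put $W_i=U_i+\psi(\zeta')L(x_i)$. Formula (9) becomes
$$\Phi_{u;h,a}=\exp(h'\cdot\zeta')\,\Big[\gamma_u^h\exp(h''\cdot\zeta'')\prod_i\big(u\cdot y_i+\omega''_{z_i}(\zeta'')+W_i\big)^{a_i}\Big].$$

Expand the bracket formally in the monomials $(\zeta'')^\nu W^{\beta'}$, and use labels with $\chi=(u,h',\nu)$. The coefficients of this expansion form $\mathsf C$; an entry is zero if the column has a different $h'$. The entries of $\mathsf R$ are
$$[t^sU^\beta]\ \exp(h'\cdot\zeta')(\zeta'')^\nu W^{\beta'},$$
or zero if the row has a different $u$. They have the required form.

Only $|\nu|\le D/m$ contributes, and the integer vector $h'$ has size $O(D/N)$. The number of relevant $\chi$ is therefore
$$O\big(N^{dr}(D/N)^dD^{f-d}\big).$$
By Lemma 7 and (12), $\Delta\in\mathfrak J_L$. Take $\Delta''=0$.

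*Type (II): $L=A\cdot y-\lambda\cdot z$.* By the definition of a value, we can write $A\eta=\sum_jB_j\otimes\alpha_j$ and $\lambda=\sum_j\ell_jB_j$, with $B_j\in F^g$ and $\ell_j$ a logarithm of $\alpha_j$.

Choose a positive integer $q$ so divisible that, for all $c\in q\mathcal O$,
$$cA\in\Gamma,\qquad cB_j\in\mathcal O^g,\qquad \gamma_{cA}=\sum_jcB_j\otimes\alpha_j\ \text{ in }\mathcal O^g\otimes F^\times.$$
The last condition can be met because its two sides are homomorphisms of $c$ that agree up to torsion. Viewing $cB_j$ in $\mathbb Z^f$, put $\ell(c)=\sum_j\ell_j\,cB_j$. Then

$$\exp\ell(c)=\gamma_{cA},\qquad \omega_z(\ell(c))=c\,\lambda\cdot z.\tag{13}$$

If $v\mid p$, we first multiply $q$ by an integer $q'$ such that $|q'\ell_j|_v\le p^{-3}$ and $\exp(q'\ell_j)=\alpha_j^{q'}$ for all $j$. This is possible because the $\alpha_j$ are units at $v$. Then (13) holds, and the coordinates of $\ell(c)$ have absolute value at most $p^{-3}$.

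The subgroup $q\mathcal OA$ of $\Gamma$ has rank $d$, so $\mathcal U$ meets $O(N^{dr-d})$ of its cosets. Choose a representative $u_0\in\mathcal U$ for each of them. Write $u\in\mathcal U$ as $u_0+cA$; the integer coordinates of $c$ are $O(N)$. Put
$$\zeta=\ell(c)+\log(1+t),\qquad W_i=U_i+cL(x_i).$$
By (13),
$$\Phi_{u;h,a}=\gamma_{u_0}^h\exp(h\cdot\zeta)\prod_i\big(u_0\cdot y_i+\omega_{z_i}(\zeta)+W_i\big)^{a_i}.$$

As a function of $(\zeta,W)$, the right side depends on $u$ only through $u_0$. Expand it in the monomials $\zeta^\nu W^{\beta'}$, and use labels with $\chi=(u_0,\nu)$ and $w\cdot\beta'\le D$. The coefficients form $\mathsf C$. The entries of $\mathsf R$ are $[t^sU^\beta]\zeta^\nu W^{\beta'}$ when $u$ lies in the coset of $u_0$, and zero otherwise. Again they have the required form.

We now bound these entries.

* If $v$ is archimedean, take $\rho=CN$, so that $|\zeta_l|\le\rho$ for $|t_l|\le\frac12$. Estimate the expansion in $\zeta$ on the polydisc of radius $2\rho$, where $|h\cdot\zeta|=O(D/m)$.
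* If $v\mid p$, take $\rho=p^{-3}$, so that $|\zeta_l|_v\le\rho$ for $|t_l|_v\le\rho$. Estimate the expansion on the polydisc of radius $p^{-2}\geq2\rho$, where $|\exp(h\cdot\zeta)|_v=1$.

In both cases, Cauchy's inequalities and (11) give
$$\|\text{entry of }\mathsf R\|_v\le\rho^{|\nu|}\exp O(D/m),\qquad \|\text{entry of }\mathsf C\|_v\le(2\rho)^{-|\nu|}\exp O(D/m).$$
The Cauchy–Binet series therefore converges absolutely. Each term has the multidegree of $\Delta$ and norm at most $2^{-\sum|\nu|}\exp O(T/m)$, where the sum runs over its $M$ labels.

Let $\Delta''$ collect the terms in which more than $M/m$ labels have $|\nu|>m^2D$. These terms have $\sum|\nu|>mT$, so
$$\|\Delta''\|_v\le 2^{-mT/2}\Big(\sum_{\text{all labels}}2^{-|\nu|/2}\Big)^M\exp O(T/m).$$
The inner sum grows only polynomially in $D$. Hence $\|\Delta''\|_v\le\exp(-T)$ for large $m$ and $D$.

There are $O(N^{dr-d}(m^2D+1)^f)$ pairs $(u_0,\nu)$ with $|\nu|\le m^2D$. By Lemma 7 and (12), every remaining term lies in $\mathfrak J_L$. So does their sum $\Delta'$, because the part of $\mathfrak J_L$ of a fixed multidegree is finite-dimensional, hence closed. ∎

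### 3.5 The product formula

Fix $v\in S$ and put $c_v=\sum_jc_{v,j}$. Complete $L_{v,1},\dots,L_{v,k_v}$ to a basis of linear forms, and use this basis as coordinates in every block. Since $\sum D_i\le T/m^2$, this changes polynomial norms by a factor $\exp O(T/m)$.

Call a monomial *good* if, for every $j\le k_v$, its exponents $\mu_i$ of $L_{v,j}(x_i)$ satisfy $w\cdot\mu\ge\tau$. By (7), a good monomial of $\Delta$ has absolute value at $\bar x=(\bar x_1,\dots,\bar x_m)$ at most
$$\exp\big(-\tau c_v+O(T/m)\big)\prod_i\|\bar x_i\|_v^{D_i}.$$

A monomial that fails the condition for some $j$ does not occur in the corresponding $\Delta'$ of Lemma 8. So the part of $\Delta$ formed by the monomials that are not good has norm at most $\exp(-T+O(T/m))$. For large $m$ we have $0<\tau$ and $\tau c_v\le T$. Therefore
$$\log|\Delta(\bar x)|_v\le\sum_iD_i\log\|\bar x_i\|_v+\log^+\|\Delta\|_v-\tau c_v+O(T/m).$$
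For $v\notin S$, the same inequality holds trivially without its last two terms.

Since $\Delta(\bar x)\neq0$, the product formula and Lemma 6 give
$$0\le\sum_iw_iD_i-c_*\tau+O(T/m)\le\Big((n-c_*)\delta+O\Big(\frac{\log m}m\Big)\Big)T.$$
But $c_*>n$ and $\delta\sim d/\sqrt m$, so the right side is negative for large $m$. This contradiction proves Theorem 1. ∎

## 4. Proofs of the corollaries

For Corollaries 2 and 3 take $K=\mathbb Q$. Write $\xi_k=\vartheta_k+\lambda_k$, where $\vartheta_k\in\mathbb Q$ and $\lambda_k$ is a value of an invariant formal logarithm $\eta_k$.

**Corollary 2(a).** We use induction on $g$; the case $g=0$ is trivial. Put $\Theta=b_0+\sum b_k\xi_k$, which is nonzero. We may assume that $(b_0,\dots,b_g)$ is primitive, that $b_1\cdots b_g\ne0$, and that $|\Theta|\,b_1^*\cdots b_g^*\le B^{-\varepsilon}$.

Take $r=1$, $\eta=(\eta_1,\dots,\eta_g)$, $z=(b_1,\dots,b_g)$ and $y=-b_0-\sum\vartheta_kb_k$. Use the forms $y-\lambda\cdot z,\ z_1,\dots,z_g$ at infinity, and $z_1,\dots,z_g$ at each $p\in S_0$.

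We have $H(x)\asymp\|x\|_\infty\asymp B$ and $\|x\|_p\asymp1$. The left side of (1) is thus $O(B^{-g-1-\varepsilon})$. By Theorem 1, it remains to treat finitely many special hyperplanes.

The hyperplane $y=0$ is special only if $\eta=0$. In that case $\Theta/\pi$ is, on this hyperplane, a linear form in $z$ with nonzero algebraic coefficients. Apply Theorem 1 with $r=0$, using $\Theta/\pi,z_2,\dots,z_g$ at infinity and $z_1,\dots,z_g$ at each $p\in S_0$. Apart from finitely many vectors, this reduces us to finitely many hyperplanes $c\cdot z=0$.

On such a hyperplane, say with $c_g\neq0$, we have
$$\Theta=b_0+\sum_{k<g}b_k\Big(\xi_k-\frac{c_k}{c_g}\xi_g\Big).$$
The induction hypothesis and $b_g^*\ge1$ give the bound. ∎

The next two proofs use the following observation. Suppose the coordinates of $x\in\mathbb Q^n$ have bounded denominators and there are $n$ forms at infinity. Then $\|x\|_p\ll1$ and $H(x)\ll\prod_{v\in S}\|x\|_v\ll\|x\|_\infty$. Hence

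$$\text{left side of (1)}\ \ll\ H(x)^{-n}\prod_{v,j}|L_{v,j}(x)|_v.\tag{14}$$

**Corollary 2(b).** Suppose $q^*\prod\langle q\xi_k\rangle\le q^{-\varepsilon}$ for infinitely many $q$. Let $p_k$ be the integer nearest to $q\xi_k$. Take $\eta$ to be the column $(\eta_k)$, with $y_k=p_k-\vartheta_kq$ and the single variable $z=q$. Use the forms $y_k-\lambda_kz$ and $z$ at infinity, and $z$ at each $p\in S_0$.

By (14) and $H(x)\ll q$, inequality (1) holds with $\varepsilon/2$ for large $q$. So infinitely many of these vectors lie in one rational hyperplane. Since $x/q\to(\lambda_1,\dots,\lambda_g,1)$, this contradicts linear independence. ∎

**Corollary 3.** We follow the deduction in [AB]. Write $\xi=\vartheta+\lambda$, where $\lambda\ne0$ is a value of an invariant $\eta_0$. Suppose that $p(k)\le Ck$ for a positive integer $C$ and infinitely many $k$. For each such $k$, two of the first $Ck+1$ blocks of length $k$ coincide. So there are integers $a$ and $0\le s<t\le Ck$ with
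$$|(b^t-b^s)\xi-a|\le b^{-k}.$$

Take $\eta=(\eta_0,-\eta_0)$, $z=(b^t,b^s)$ and $y=a-\vartheta(b^t-b^s)$. Use the forms $y-\lambda z_1+\lambda z_2,\ z_1,\ z_2$ at infinity, and $z_1,z_2$ at the primes dividing $b$. The product of their absolute values is at most $b^{-k}$, and $H(x)\ll b^{Ck}$.

By (14), inequality (1) holds with $\varepsilon=1/(2C)$ for large $k$. Hence, for infinitely many $k$, the vectors represent one projective point or lie on one special hyperplane. For large $k$ we have $y\neq0$, because $|\lambda|(b^t-b^s)\ge|\lambda|$. So $z_1/z_2=b^{t-s}$ is constant for infinitely many $k$.

Let $S_0$ be the set of primes dividing $b$, and put $q=b^t-b^s$. For these $k$, the number $q^*$ is constant, $q\le b^{Ck}$, and $\langle q\xi\rangle\le b^{-k}$. This contradicts Corollary 2(b) with $\varepsilon=1/(2C)$. ∎

**Corollary 4.** Choose conjugates $(1,\eta_1),\dots,(1,\eta_R)$ of $(1,\eta_0)$ that form a basis of the span. Let $K$ be a number field over which they are invariant. Take $r=R$, $g=1$ and $\eta=(\eta_j)_j$. To a reduced fraction $p/q$ near $\xi$ attach $x=(p,\dots,p,q)$, so that $H(x)\asymp q$.

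For each archimedean $v$, view $\iota_v$ as an automorphism of $\overline{\mathbb Q}$, and write $(1,\iota_v^{-1}\eta_0)=\sum_j A_j(1,\eta_j)$. The form $\iota_v(A)\cdot y-\xi z$ is admissible at $\iota_v$, and its value at $x$ is $p-\xi q$. With this one form at each archimedean place, the left side of (1) is $O(|\xi-p/q|)$.

No such $x$ with $p\ne0$ lies on a special hyperplane, because $u\eta=0$ and $\sum u_j=0$ force $u=0$. Theorem 1 therefore gives $\mu(\xi)\le R+1$.

For $\xi=E(b,k)$ with $k\neq0$, irrationality follows from the Hermite–Lindemann theorem. The formal logarithm given by partial fractions is invariant over $\mathbb Q(b,k)$, so $R\le[\mathbb Q(b,k):\mathbb Q]$. ∎

## References

* [AB] B. Adamczewski, Y. Bugeaud, *On the complexity of algebraic numbers I. Expansions in integer bases*, Ann. of Math. 165 (2007), 547–565.
* [BG] E. Bombieri, W. Gubler, *Heights in Diophantine Geometry*, Cambridge University Press, 2006.
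* [C1] G. V. Chudnovsky, *Irrationality exponents of logarithmic numbers: Values, quotients, and graded approximation*, arXiv:2610.28079.
* [C2] G. V. Chudnovsky, *Linear forms in logarithms of rational numbers: an ineffective measure with the best possible exponent*, arXiv:2611.30820.
* [C3] G. V. Chudnovsky, *Logarithms of algebraic numbers: the irrationality exponent and the rank of conjugate ratios*, arXiv:2611.35134.
* [Co] A. Cobham, *Uniform tag sequences*, Math. Systems Theory 6 (1972), 164–192.
* [E] L. Euler, *Speculationes super formula integrali $\int x^n dx/\sqrt{aa-2bx+cxx}$, ubi simul egregiae observationes circa fractiones continuas occurrunt* (E606), Opera Omnia I.18, 244–264; German translation by A. Aycock, 2012.
* [La] M. Laurent, *Sur quelques résultats récents de transcendance*, Astérisque 198–200 (1991), 209–230.
* [LJZ] J. Liu, K. Jiang, P. Zhang, *Irrationality exponents of logarithms of positive rational numbers*, arXiv:2610.10192.
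* [Lz] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.
* [O] OpenAI, *The irrationality exponent of $\pi$ is 2*, preprint, 24 September 2026, github.com/openai/math.
* [P] P. Philippon, *Lemmes de zéros dans les groupes algébriques commutatifs*, Bull. Soc. Math. France 114 (1986), 355–383.
* [Y1] Y.-K. Yu, *The base-$b$ irrationality exponent of $\pi$ is one*, arXiv:2612.06532.
* [Y2] Y.-K. Yu, *Ridout's theorem for $\pi$*, arXiv:2612.11441.
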